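\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[A Mobile Impurity in a Fermi Gas]{On the Infrared Problem for a Mobile Impurity in a Fermi Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A particle of finite mass is coupled by a short-range potential to an ideal Fermi gas at positive density. We study its quasi-particle weight $Z$ in the thermodynamic limit. In dimensions two and three we prove that $Z>0$ for every finite mass, provided the coupling is below a threshold which does not depend on the mass. Thus recoil removes Anderson's orthogonality catastrophe, and the Fermi polaron exists. In dimension one, for any mass and any coupling, we prove that the squared overlap of the free and interacting ground states on a ring of length $L$ is at most $L^{-E'(\mu)^2/2+o(1)}$. Here $E(\mu)$ is the energy of the impurity as a function of the Fermi energy, and the exponent is the one predicted in the physics literature. In particular $Z=0$ whenever $E'(\mu)\neq0$, which is the case for repulsive forces. \textbf{MSC}: 81V70; 81Q10; 82B10
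\end{abstract}

\maketitle

\section{Introduction}

This paper deals with one quantum particle, the impurity, moving in an ideal Fermi gas at zero temperature and positive density. The gas has particle-hole excitations of arbitrarily small energy, and the impurity may be dressed by infinitely many of them. Whether this happens is measured by the \emph{quasi-particle weight} $Z$, the squared overlap between the bare and the dressed impurity in the thermodynamic limit. When $Z>0$ the dressed impurity is the \emph{Fermi polaron} seen in cold atomic gases \cite{SWSZ}. We want to know when $Z$ vanishes.

For an impurity of infinite mass, Anderson \cite{An1} found that the overlap decays like a power of the size of the system. Upper bounds of this form are proved in \cite{KOS,GKM,GKMO}. These proofs use the fact that both ground states are Slater determinants.

For finite mass, recoil couples the fermions to one another and this structure is lost. It has long been expected that recoil restores $Z>0$ in dimension $d\ge2$, at least at weak coupling, but not in dimension one \cite{MRT,No,RK}. The case $d=2$ has been disputed \cite{An2}. For $d=1$ the model with equal masses and a contact interaction is solvable by the Bethe ansatz, and its overlap and Green function are studied in \cite{CZ,GPZ}. Away from this point, phenomenological arguments express the exponent through derivatives of the impurity energy \cite{KG,ISG}. The mathematical work on mobile impurities known to us concerns the construction of the Hamiltonian, its energy, and effective dynamics at high density; see for instance \cite{GL,MS,JMPP}. We know of no proof of either half of the expected dichotomy for a non-integrable model.

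We prove both halves. Our starting point is the work of Amour, Faupin, Gr\'ebert and Guillot \cite{AFGG} on an electron coupled to photons. They show that the dressed electron belongs to Fock space exactly when the derivative of its energy with respect to the total momentum vanishes. Their idea is that a soft mode couples to the particle through the derivative of the Hamiltonian with respect to a parameter. The Feynman--Hellmann formula and the regularity of the ground state energy allow one to replace this operator by a number. If the number is not zero, the soft modes are displaced by a function which is not square integrable.

In the one-dimensional Fermi gas the soft modes are sound waves. A long wave acts on the impurity as a change of the Fermi energy $\mu$, so the relevant number is $E'(\mu)$. We show that the same replacement can be made, at any coupling, and that it yields a power law. In higher dimensions the corresponding logarithmic divergence is multiplied by a factor which decays with the displacement of the impurity. We prove that the impurity moves far enough to make it converge.

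Subsection \ref{ss:model} defines the model. The results are stated and discussed in Subsection \ref{ss:results}.

\subsection{The model}\label{ss:model}

Let $d\in\{1,2,3\}$, let $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$, and let $\mathcal F$ be the antisymmetric Fock space over $\mathrm L^2(\mathbb T_L)$. Fix the Fermi energy $\mu=k_F^2>0$ and set
\begin{equation}
p=-i\nabla,\qquad \epsilon=p^2-\mu,\qquad \Pi=\one(\epsilon<0),\qquad N=\operatorname{rank}\Pi .
\end{equation}
For $d=1$ we take $L=\pi N/k_F$ with $N$ odd. The density is then exactly $\varrho=k_F/\pi$, and the Fermi velocity is $v=2k_F=2\pi\varrho$.

The Fermi sea $\Omega_F\in\mathcal F$ is the Slater determinant of the range of $\Pi$. An \emph{excitation} is an occupied plane wave outside this range or an empty one inside it. The number of excitations is denoted by $\mathcal N$. The free Hamiltonian of the gas,
\begin{equation}
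H_f=\dG(\epsilon)-\Tr\Pi\epsilon\ \ge0,
\end{equation}
is the sum of $|\epsilon(k)|$ over all excitations.

The impurity has position $X$ and momentum $p_X$. Let $\kappa>0$ be the mass of a fermion divided by the mass of the impurity. Let $V\in \mathrm C_0^2(\mathbb R^d)$ be real, $V_X=V(\cdot-X)$, and let $g\in\mathbb R$. For $L$ large the Hamiltonian on $\mathrm L^2(\mathbb T_L)\otimes\mathcal F$ is
\begin{equation}
H=\kappa p_X^2+H_f+g\,\dG(V_X).
\end{equation}
It conserves the number of fermions, and it contains no infrared or ultraviolet cutoff. We write $E_L$ for its ground state energy on the $N$-fermion subspace.

The bare impurity at rest is the unit vector $\Omega=L^{-d/2}\otimes\Omega_F$. Its Green function and its quasi-particle weight are
\begin{equation}\label{eq:defZ}
\mathcal G_L(t)=\big(\Omega,e^{-t(H-E_L)}\Omega\big),\qquad Z=\lim_{t\to\infty}\limsup_{L\to\infty}\mathcal G_L(t).
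\end{equation}
The function $\mathcal G_L$ is non-increasing. It is the Laplace transform of the spectral function of the impurity, and $Z$ is the mass of the atom which this function has at the ground state energy in the thermodynamic limit. Finally, $Z_L$ denotes the squared norm of the projection of $\Omega$ onto the $N$-fermion ground states. Clearly $Z_L\le\mathcal G_L(t)$ for all $t$.

\subsection{Results and comments}\label{ss:results}

In dimension one everything rests on the dependence of the energy on $\mu$, which is described by the following theorem.

\begin{theorem}\label{thm:energy}
Let $d=1$, $\kappa>0$ and $g\in\mathbb R$.
\begin{itemize}
\item[(i)] The limit $E(\mu)=\lim_{L\to\infty}E_L$ exists and is locally semiconcave in $\mu$. Hence the interval $\partial E(\mu)=[E'(\mu+),E'(\mu-)]$ is well defined, and it is a single point for all but countably many $\mu$. If $gV\neq0$ and $gxV'(x)\le0$ for all $x$, then $E'(\mu+)>0$ for every $\mu$.
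\item[(ii)] For all $A,\delta>0$ there are $t_0$ and $C$ with the following property. Let $t_0\le t\le L$, and let $w\in \mathrm C^2(\mathbb T_L)$ be real with
\begin{equation}\label{eq:slow}
\|w^{(m)}\|_1+t\|w^{(m)}\|_\infty\le At^{-m},\qquad m=0,1,2.
\end{equation}
Then, on the $N$-fermion subspace,
\begin{equation}\label{eq:key}
H-E_L+\dG(w)\ \ge\ \varrho\int w-\frac1{2\pi v}\int w^2-\max_{\nu\in\partial E(\mu)}\nu\,w(X)-\frac\delta t-\frac CL .
\end{equation}
\end{itemize}
\end{theorem}

The first two terms on the right of \eqref{eq:key} are the Thomas--Fermi energy of the free gas to second order. The third says that a slowly varying potential sees the dressed impurity as a point carrying $-E'(\mu)$ fermions. The error $\delta/t$ is small compared with the energy of one sound quantum of wavelength $t$, and this is the precision we need. The step corresponding to \cite[Lemma 2.4]{AFGG} is Lemma \ref{lm:FH} below. In \cite{AFGG} H\"older continuity of the derivative is used, and it is proved at small coupling. Here one-sided derivatives suffice, and they exist at every coupling.

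We now state the main theorem.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{itemize}
\item[(i)] Let $d=1$, $\kappa>0$ and $g\in\mathbb R$. Let $\nu$ be the point of $\partial E(\mu)$ closest to $0$, so that $\nu=E'(\mu)$ if the derivative exists. For every $\delta>0$ there is $C_\delta$ such that
\begin{equation}
\mathcal G_L(t)\le C_\delta\,t^{-\nu^2/2+\delta},\qquad 1\le t\le L.
\end{equation}
In particular $Z_L\le C_\delta L^{-\nu^2/2+\delta}$, and $Z=0$ if $\nu\ne0$.
\item[(ii)] Let $d\in\{2,3\}$. There are $g_0>0$ and $C$, depending only on $d$, $\mu$ and $V$, such that for $|g|\le g_0$ and all $\kappa>0$, the energy $E_L$ and the function $\mathcal G_L(t)$ converge as $L\to\infty$, and
\begin{equation}\label{eq:Zlower}
Z\ \ge\ (2+\kappa^{-1})^{-Cg^2}.
\end{equation}
\end{itemize}
\end{theorem}

For weak, non-zero repulsive forces the Fermi polaron therefore exists in dimensions two and three and does not exist in dimension one, whatever its mass.

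The exponent $E'(\mu)^2/2$ is the value which the theory of \cite{KG,ISG} predicts at zero momentum. The bound \eqref{eq:Zlower} has the power-law dependence on the mass predicted in \cite{RK}. Since $g_0$ does not depend on $\kappa$, it covers heavy impurities for which $g^2\log\kappa^{-1}$ is large, so that the second order correction to $Z$ is not small. Some restriction on $g$ is expected to be necessary, because for strong attraction the polaron should give way to a molecule \cite{PS}.

We do not prove a matching lower bound in (i). In (ii) the limits are taken in the order \eqref{eq:defZ}, and we make no claim about $Z_L$. Non-zero total momenta are not considered.

To prove (i) we combine \eqref{eq:key} with Davies' method of exponential weights \cite{Da}. The weight is a non-unitary displacement of the sound modes, built one length scale at a time. It plays the part of the Bogoliubov transformation of \cite{AFGG}.

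Part (ii) needs other tools. We integrate out the fermions and compare the partition functions at times $T$ and $2T$, as is done for the Nelson model in \cite{LMS}. The logarithm of the fermion determinant turns out to be a sum of uniformly small terms attached to dyadic time intervals. We then show that the impurity moves freely during many unit time intervals. This last step adapts ideas from long-range percolation \cite{AN} and from the interval representation of polaron path measures \cite{MV,BP}.

Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorem \ref{thm:energy} in the appendix.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We write $\langle B\rangle_\xi=(\xi,B\xi)$. Constants $C$ never depend on $L$ or on a time variable. Let $\tilde E_L$ be the ground state energy of $H$ when the number of fermions is not fixed. The first lemma holds in all three dimensions.

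\begin{lemma}\label{lm:prelim}
\leavevmode
\begin{itemize}
\item[(a)] For every bounded real function $r$,
\begin{equation}\label{eq:crude}
\pm\dG(r)\le C\big(\|r\|_1+\|r\|_\infty H_f\big).
\end{equation}
Moreover $\kappa p_X^2+H_f\le2H+C$ and $-C\le\tilde E_L\le E_L\le C$.
\item[(b)] For every $\delta>0$ there is $m$ such that, for all large $L$, the range of $P_m=\one(\mathcal N\le m)$ contains a unit vector $\xi$ with $\langle H\rangle_\xi\le\tilde E_L+\delta$.
\item[(c)] If $d=1$, then $E_L-\tilde E_L\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Recall that $\|\dG(a)\|\le\|a\|_{\tr}$ for fermions. With $P=\one(\epsilon\le\Lambda)$ we have $|r|\le2P|r|P+2\|r\|_\infty P^\perp$. Hence
\[
\dG(|r|)\le C_\Lambda\|r\|_1+2\Lambda^{-1}\|r\|_\infty H_f .
\]
Taking $\Lambda$ large, and using $E_L\le\langle H\rangle_\Omega$, we obtain (a).

Let $\chi\in \mathrm C_0^\infty$ equal $1$ on the support of $V$. For a spectral projection $P\le\one(\epsilon\le1)$ of $\epsilon$,
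\begin{equation}\label{eq:tracenorm}
\|V_XP\|_{\tr}\le\|V_X(1+p^2)^{-1}\|_{\HS}\|(1+p^2)\chi_XP\|_{\HS}\le C(L^{-d}\operatorname{rank}P)^{1/2}.
\end{equation}
Take $P=\one(|\epsilon|\le\sigma)$ with $0<\sigma<1$, and define $H^\sigma$ by replacing $V_X$ with $P^\perp V_XP^\perp$. For large $L$, \eqref{eq:tracenorm} gives $\|H-H^\sigma\|\le C\sqrt\sigma$.

The operator $H^\sigma$ has compact resolvent, and the modes in the range of $P$ are decoupled. So it has a normalized ground state $\Psi$ with a definite number of fermions and no excitation in these modes. By (a), $\langle\mathcal N\rangle_\Psi\le C/\sigma$. The part of $H^\sigma$ which does not commute with $\mathcal N$ is bounded, by \eqref{eq:tracenorm} applied to $\Pi$. Therefore
\[
\big\langle H^\sigma-\inf\sigma(H^\sigma)\big\rangle_{P_m\Psi}=-(P_m\Psi,H^\sigma P_m^\perp\Psi)\le C(\sigma m)^{-1/2}.
\]
Choosing $\sigma$ small and then $m$ large proves (b).

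The number of fermions in $\Psi$ differs from $N$ by at most $C/\sigma$. For $d=1$ we correct it by creating excitations in the decoupled modes closest to the Fermi level. This costs at most $C\sigma^{-2}L^{-1}$. Letting $L\to\infty$ and then $\sigma\to0$ gives (c).
\end{proof}

\subsection{Dimension one}

We use the strong Szeg\H o theorem in the following form \cite[Section 2.1 and Chapter 6]{Si}. If $f$ is a smooth real function on the circle, with mean zero and Fourier coefficients $\hat f_m$, then the Toeplitz determinants of $e^f$ increase to $\exp\sum_{m\ge1}m|\hat f_m|^2$. Consequently
\begin{equation}\label{eq:szego}
\big\langle e^{\dG(f)}\big\rangle_{\Omega_F}\le\exp\sum_{m\ge1}m|\hat f_m|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We may assume $\nu\neq0$. Throughout, $k=2\pi m/L$ with $m\in\mathbb Z$. For $1\le t\le L$ let
\begin{equation}
u_t(x)=\frac{\pi\nu v}{2L}\sum_{k\ne0}e^{-v|k|t+ikx}=\frac\nu2\Big(\sum_{l\in\mathbb Z}\frac{v^2t}{(x+lL)^2+v^2t^2}-\frac{\pi v}L\Big).
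\end{equation}
This function has mean zero and obeys bounds of the form \eqref{eq:slow} for every order of derivative. Also
\begin{equation}\label{eq:u}
u_t/\nu\ge-C/L,\qquad u_t(0)=\frac\nu{2t}+O(L^{-1}).
\end{equation}

\emph{Step 1: the weight.} Let $t_0=2^{j_0}$ be large, depending on $\delta$, and let $t_0<T=2^J\le L$. For $j_0\le j<J$ choose a point $y_j\in\mathbb T_L$. Put $y(s)=y_j$ for $2^j\le s<2^{j+1}$, and
\[
\varphi_t=\int_t^Tu_s(\cdot-y(s))\,ds .
\]
Whatever the points $y_j$, the Fourier coefficients of $\varphi_t$ satisfy
\begin{equation}\label{eq:fourier}
|\hat\varphi_{t,m}|\le\frac{|\nu|}{4|m|}\big(e^{-v|k|t}-e^{-v|k|T}\big).
\end{equation}
By Parseval's identity and $\sum_{k>0}e^{-2vkt}\le L/(4\pi vt)$,
\begin{equation}\label{eq:parseval}
\varrho\int(\varphi_t')^2\le\frac{\nu^2}{16t},\qquad\frac1{2\pi v}\int u_t^2\le\frac{\nu^2}{16t}.
\end{equation}
For $l\ge1$ we also have $\|\varphi_t^{(l)}\|_\infty\le Ct^{-l}$ and $\|\varphi_t^{(l)}\|_2\le Ct^{1/2-l}$. Hence
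\[
w_t=-u_t(\cdot-y(t))-(\varphi_t')^2
\]
satisfies \eqref{eq:slow}, with $A$ independent of $t_0$, $T$, $L$ and the $y_j$.

To keep the points $y_j$ near the impurity, let $\eta_j(x)$ be the positive multiple of $\exp(-2^{-2j/3}|x|)$ which is normalized in $\mathrm L^2(\mathbb T_L)$. For $2^j\le t<2^{j+1}$ define
\begin{equation}
F_t=\exp\Big(\sum_{i=1}^N\varphi_t(x_i)+\nu\varphi_t(X)\Big)\prod_{l=j}^{J-1}\eta_l(X-y_l).
\end{equation}
Then $|\partial_X\log F_t|\le Ct^{-2/3}$.

\emph{Step 2: a differential inequality.} Let $\Psi$ be a unit vector with $N$ fermions, and let $\Psi_t=e^{-(T-t)(H-E_L)}\Psi$. The IMS formula gives, for $2^j<t<2^{j+1}$,
\[
\tfrac12\partial_t\|F_t\Psi_t\|^2=\big\langle H-E_L+\dG(w_t)-\nu u_t(X-y_j)-\kappa(\partial_X\log F_t)^2\big\rangle_{F_t\Psi_t}.
\]
We apply \eqref{eq:key} with $\delta/2$ in place of $\delta$. For $\nu'\in\partial E(\mu)$ we have $(\nu'-\nu)\nu\ge0$. By \eqref{eq:u} it follows that
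\[
-\nu'w_t(X)-\nu u_t(X-y_j)\ge-CL^{-1}-Ct^{-2}.
\]
Together with \eqref{eq:parseval} this yields
\[
\partial_t\|F_t\Psi_t\|^2\ge-\Big(\frac{\nu^2}{4t}+\frac\delta t+\frac C{t^{4/3}}+\frac CL\Big)\|F_t\Psi_t\|^2 .
\]
Let $M(t)$ be the integral of $\|F_t\Psi_t\|^2$ over $y_j,\dots,y_{J-1}$. Because each $\eta_l$ is normalized, $M$ is continuous at the dyadic times and $M(T)=1$. Therefore
\begin{equation}\label{eq:M}
M(t_0)\le CT^{\nu^2/4+\delta}.
\end{equation}

\emph{Step 3: comparison with the Fermi sea.} Set
\[
\bar\varphi=\sum_{j=j_0}^{J-1}\int_{2^j}^{2^{j+1}}u_s*\eta_j^2\,ds,\qquad Q=\sum_{i=1}^N\bar\varphi(x_i-X).
\]
Jensen's inequality for the probability density $\prod_l\eta_l(X-y_l)^2$ gives
\[
\int F_{t_0}^2\,dy\ge e^{2Q+2\nu\bar\varphi(0)}.
\]
For $s\in[2^j,2^{j+1}]$ we have $|u_s*\eta_j^2(0)-u_s(0)|\le Cs^{-4/3}$. So \eqref{eq:u} implies $\bar\varphi(0)=\frac\nu2\log(T/t_0)+O(1)$, and \eqref{eq:M} becomes
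\[
\|e^Q\Psi_{t_0}\|^2\le C_\delta T^{-3\nu^2/4+\delta}.
\]
The function $\bar\varphi$ has mean zero and satisfies \eqref{eq:fourier} with $t=t_0$. By \eqref{eq:szego},
\[
\log\|e^{-Q}\Omega\|^2\le\frac{\nu^2}4\sum_{m\ge1}\frac{e^{-vkt_0}-e^{-vkT}}m\le\frac{\nu^2}4\log\frac T{t_0}.
\]
The Cauchy--Schwarz inequality now gives $|(\Omega,\Psi_{t_0})|^2\le C_\delta T^{-\nu^2/2+\delta}$. The supremum of the left side over $\Psi$ is $\mathcal G_L(2T-2t_0)$. Since $\mathcal G_L$ is non-increasing and at most $1$, the theorem follows.
\end{proof}

\subsection{Dimensions two and three}

In this subsection $|g|\le g_0\le1$, and the constants do not depend on $g$, on $\kappa$ or on the path introduced next.

Let $(X_t)$ be Brownian motion with generator $\kappa\Delta$ and $X_0=0$. Its law is $\mathbb P$ and its expectation is $\mathbb E$. Let $U$ be the solution at time $T$ of $\partial_tU=-(\epsilon+gV_{X_t})U$, $U(0)=1$. Put $\mathcal U=e^{T\Tr\Pi\epsilon}\Gamma(U)$. The Feynman--Kac formula in the variable $X$ gives
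\begin{equation}
(\Omega,e^{-TH}\Omega)=\mathbb E\,D_L,\qquad D_L=\langle\mathcal U\rangle_{\Omega_F}=e^{T\Tr\Pi\epsilon}\det(\Pi U\Pi).
\end{equation}
The number $D_L$ is real. It is unchanged if the path is translated, or if it is reversed in time, which replaces $U$ by $U^*$.

Define $(\theta_tf)(x)=|V(x)|^{1/2}f(x+X_t)$ for $x\in\operatorname{supp}V$, and
\[
S^r(t)=\one_{t>0}\,e^{-t\epsilon},\qquad S^\Pi(t)=e^{-t\epsilon}\Pi,\qquad S=S^r-S^\Pi .
\]
Let $K$ be the operator on $\mathrm L^2([0,T];\mathrm L^2(\operatorname{supp}V))$ with kernel
\[
K(t,s)=g(\sgn V)\,\theta_tS(t-s)\theta_s^* .
\]
Define $K^r$ and $K^\Pi$ in the same way from $S^r$ and $S^\Pi$. The Volterra operator $1+K^r$ is invertible. Summing the Dyson series, we find
\[
e^{T\epsilon}\Pi U\Pi=\Pi-B_1(1+K^r)^{-1}B_2,
\]
where $B_1f=\int\Pi e^{t\epsilon}\theta_t^*f(t)\,dt$ and $(B_2f)(s)=g(\sgn V)\theta_se^{-s\epsilon}\Pi f$. Since $B_2B_1=K^\Pi$,
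\begin{equation}\label{eq:det}
D_L=\det\big(1-(1+K^r)^{-1}K^\Pi\big)=\det\big((1+K^r)^{-1}(1+K)\big).
\end{equation}

These operators also make sense with $\mathbb T_L$ replaced by $\mathbb R^d$. Fix $T$ and a continuous path, and let $L\to\infty$. Then $K^r$ converges in norm, by the method of images. The operator $K^\Pi$ is a Riemann sum of rank one operators which depend continuously on the momentum, so it converges in trace norm. Moreover $\|(1+K^r)^{-1}\|$ and $\|K^\Pi\|_{\tr}$ are bounded uniformly in $L$ and in the path.

From now on $K$ denotes the infinite volume operator, and $D(a,b)$ is the determinant \eqref{eq:det} for the time interval $[a,b]$, with $D(a,a)=1$. It depends only on the increments of the path in $[a,b]$. By dominated convergence,
\begin{equation}\label{eq:G}
G(T):=\lim_{L\to\infty}(\Omega,e^{-TH}\Omega)=\mathbb E\,D(0,T).
\end{equation}

\begin{lemma}\label{lm:kernel}
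For every $T$ and every path, $\|K\|\le C|g|$, and
\begin{equation}\label{eq:HS}
\|K(t,s)\|_{\HS}^2\le Cg^2
\begin{cases}
|t-s|^{-3/2},&|t-s|\le1,\\
|t-s|^{-2}(1+|X_t-X_s|)^{-1},&|t-s|\ge1.
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
For $\pm t>0$ the convolution kernel of $S(t)$ is
\[
S(x,t)=\pm\int_{\pm\lambda>0}e^{-t\lambda}h(\lambda,x)\,d\lambda,\qquad h(\lambda,x)=c_d\,r^{d-2}j(r|x|).
\]
Here $r=\sqrt{\mu+\lambda}$ and $j(s)=\int_{\mathbb S^{d-1}}e^{is\omega_1}d\omega$, and $h=0$ for $\lambda<-\mu$. As $d\ge2$, we have $|j(s)|+|j'(s)|\le C(1+s)^{-1/2}$. This gives
\[
|S(x,t)|\le C|t|^{-1}(1+|x|)^{-1/2},\qquad|t|\ge1 .
\]
For $|t|\le1$ Plancherel's theorem gives $\|S(\cdot,t)\|_2^2\le C|t|^{-d/2}$. These two bounds prove \eqref{eq:HS}.

For $r\ge k_F/2$,
\[
|j(r|x|)-j(k_F|x|)|\le C\min\big(|x|^{-1/2},|r-k_F||x|^{1/2}\big)\le C|r-k_F|^{1/2}.
\]
It follows that $|h(\lambda,x)-h(0,x)|\le C|\lambda|^{1/2}$ for all $\lambda$ and $x$. Therefore
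\[
|S(x,t)-h(0,x)/t|\le C|t|^{-3/2},\qquad|t|\ge1 .
\]
By Schur's test, this remainder and the region $|t-s|<1$ contribute at most $C|g|$ to $\|K\|$.

The term left over involves $h(0,x)$, which is an average of plane waves $e^{ikx}$. Each plane wave contributes $g$ times a fixed rank one operator in space, tensored with the operator of kernel
\[
e^{ikX_t}\,\frac{\one_{|t-s|\ge1}}{t-s}\,e^{-ikX_s}.
\]
This is unitarily equivalent to a truncated Hilbert transform, so its norm is bounded independently of $T$ and of the path.
\end{proof}

We choose $g_0$ so that $\|K\|\le1/2$. Then $D(a,b)$ never vanishes, and it is positive by continuity in $g$. For intervals $I=[a,a']$ and $J=[b,b']$ with $a'\le b$, define their interaction by
\begin{equation}
\Phi(I,J)=\log\frac{D(a,b')\,D(a',b)}{D(a,b)\,D(a',b')}.
\end{equation}
It is additive in $I$ and in $J$, and it depends only on the increments of the path in $[a,b']$.

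\begin{lemma}\label{lm:interaction}
We have $|\log D(a,a+1)|\le C|g|$. If $\chi$ is a bounded function equal to $1$ almost everywhere on $I$ and to $0$ almost everywhere on $J$, then
\begin{equation}\label{eq:Phi}
|\Phi(I,J)|\le16\iint_{[a,b']^2}|\chi(t)-\chi(s)|^2\,\|K(t,s)\|_{\HS}^2\,dt\,ds .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:det}, because $\|K^r\|+\|K^\Pi\|_{\tr}\le C|g|$ on an interval of length one.

For the second we work on $[a,b']$. Let $q$ be the function equal to $\alpha$ on $I$, to $1$ on $[a',b]$ and to $\beta$ on $J$, where $\alpha,\beta\in[0,1]$. Put
\[
D(q)=\det\big((1+K^rq)^{-1}(1+Kq)\big).
\]
Then $\Phi(I,J)$ is the integral of $\partial_\alpha\partial_\beta\log D(q)$ over $[0,1]^2$.

Let $\mathcal K=(1+Kq)^{-1}K$ and $\mathcal K^r=(1+K^rq)^{-1}K^r$. Their difference is trace class, and
\[
\partial_\alpha\log D(q)=\Tr\one_I(\mathcal K-\mathcal K^r)\one_I .
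\]
Now $\partial_\beta\mathcal K=-\mathcal K\one_J\mathcal K$, and the same holds for $\mathcal K^r$. Since $I$ precedes $J$, we have $\one_I\mathcal K^r\one_J=0$. Hence
\[
\partial_\alpha\partial_\beta\log D(q)=-\Tr\one_I\mathcal K\one_J\mathcal K\one_I=\Tr\one_I[\chi,\mathcal K]\one_J[\chi,\mathcal K]\one_I .
\]
Finally $[\chi,\mathcal K]=(1+Kq)^{-1}[\chi,K](1+qK)^{-1}$, so that $\|[\chi,\mathcal K]\|_{\HS}\le4\|[\chi,K]\|_{\HS}$.
\end{proof}

Two cases of \eqref{eq:Phi} will be used. If $I$ and $J$ are adjacent, we take $\chi=\one_I$. If they are separated by a gap at least as long as each of them, we take $\chi$ affine on the gap. With \eqref{eq:HS} we obtain
\begin{equation}\label{eq:twocases}
|\Phi(I,J)|\le Cg^2\log(2+|I|)\qquad\text{and}\qquad|\Phi(I,J)|\le Cg^2,
\end{equation}
respectively.

The next lemma is the place where the finiteness of the mass enters. Let $\mathbb P_T=G(T)^{-1}D(0,T)\,\mathbb P$, with expectation $\mathbb E_T$.

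\begin{lemma}\label{lm:recoil}
There is an absolute constant $\gamma>0$ such that, if $g_0$ is small enough, then for $1\le t\le T$ and $y\in\mathbb R^d$,
\begin{equation}
\mathbb E_T\,(1+|X_t-y|)^{-1}\le C(1+\kappa^{-1/2})\,t^{-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $2^n\le t<2^{n+1}$. We may assume that $n$ is large. The intervals $[i,i+1]\subset[0,2^n]$ with $i$ an integer will be called cells.

\emph{Step 1: dyadic decomposition.} By additivity, $\log D(0,2^n)$ is the sum of the terms $\log D(i,i+1)$ and of the interactions of all pairs of cells. Each pair of non-adjacent cells lies in exactly one product $I\times J$, where $I$ and $J$ are non-adjacent dyadic intervals of equal length whose parents are adjacent. Grouping the pairs accordingly, we get
\[
\log D(0,2^n)=\sum_{\Lambda\in\mathcal I}\Phi_\Lambda .
\]
Each $\Lambda\in\mathcal I$ has a level $j\ge0$ and is a union of at most four consecutive dyadic intervals of length $2^j$. Each such union occurs at most once on each level, so a cell lies in at most ten intervals $\Lambda$ of a given level. The term $\Phi_\Lambda$ depends only on the increments of the path in $\Lambda$. By Lemma \ref{lm:interaction} and \eqref{eq:twocases}, $|\Phi_\Lambda|\le\beta:=C|g|$ for all $\Lambda$, and $|\Phi_\Lambda|\le Cg^2$ on the levels $j\ge1$.

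Define $k$ by $n\le2^{n-k}<2n$. There are at most $8n$ intervals of level greater than $k$. We delete their terms from $\log D(0,T)$, together with $\Phi([0,2^n],[2^n,T])$. By \eqref{eq:twocases},
\begin{equation}\label{eq:compare}
\mathbb P_T\le e^{Cg^2n}\,\mathbb P',
\end{equation}
where $\mathbb P'$ is the probability measure proportional to
\[
D(2^n,T)\exp\Big(\sum_{\text{level}(\Lambda)\le k}\Phi_\Lambda\Big)\,\mathbb P .
\]

\emph{Step 2: free cells.} Given a path distributed according to $\mathbb P'$, mark the intervals $\Lambda$ of level at most $k$ independently, each with probability $1-e^{-\Phi_\Lambda-\beta}$. The joint law of the path and the marks is proportional to
\[
D(2^n,T)\prod_{\Lambda\text{ marked}}\big(e^{\Phi_\Lambda+\beta}-1\big)\,\mathbb P .
\]
Call a cell free if it lies in no marked interval, and let $n_f$ be the number of free cells. Conditionally on the marks, the increments over the free cells are independent Brownian increments, and they are independent of all other increments. So $X_t$ contains an independent Gaussian summand of covariance $2\kappa n_f$. As $d\ge2$,
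\begin{equation}\label{eq:gauss}
\mathbb E'(1+|X_t-y|)^{-1}\le\mathbb E'\min\big(1,C(\kappa n_f)^{-1/2}\big).
\end{equation}
The quantity inside the last expectation increases with the set of marks. Each marking probability is at most $1-e^{-2\beta}$. We may therefore bound \eqref{eq:gauss} by assuming that the marks are independent and have exactly this probability.

\emph{Step 3: there are many free cells.} Consider a dyadic block of length $2^k$. For cells $i,i'$ in the block, let $m_{ii'}$ be the number of intervals $\Lambda$ of level at most $k$ containing both. Then
\[
m_{ii}\le10(k+1),\qquad m_{ii'}\le10\log_2\frac{2^{k+3}}{1+|i-i'|}.
\]
Choose $g_0$ so that $e^{20\beta}\le\sqrt2$. Let $\Sigma$ be the sum of $e^{2\beta m_{ii}}$ over the free cells of the block. Its mean is $2^k$, and its second moment is
\[
\sum_{i,i'}e^{2\beta m_{ii'}}\le\sum_{i,i'}\Big(\frac{2^{k+3}}{1+|i-i'|}\Big)^{1/2}\le c_1\,4^k
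\]
with an absolute constant $c_1$. By the Paley--Zygmund inequality, $\Sigma\ge2^{k-1}$ with probability at least $c_0=1/(4c_1)$. On this event the block contains at least $2^{(k-3)/2}$ free cells.

There are at least $n$ blocks. If we keep every fourth block, the corresponding events depend on disjoint sets of marks. Thus $n_f<2^{(k-3)/2}$ has probability at most $(1-c_0)^{n/4}$. By \eqref{eq:compare} and \eqref{eq:gauss},
\[
\mathbb E_T(1+|X_t-y|)^{-1}\le e^{Cg^2n}\big((1-c_0)^{n/4}+C\kappa^{-1/2}2^{-k/4}\big).
\]
Since $2^k>2^n/(2n)$, this proves the lemma when $g_0$ is small.
\end{proof}

We must also check that the decay rate of $G$ is the true ground state energy. Let $E_*=\liminf_{L\to\infty}\tilde E_L$.

\begin{lemma}\label{lm:threshold}
We have $\liminf_{T\to\infty}T^{-1}\log G(T)\ge-E_*$.
\end{lemma}

\begin{proof}
Let $\delta$, $m$ and $\xi$ be as in Lemma \ref{lm:prelim}(b). We use Jensen's inequality and the Feynman--Kac formula. Since $P_m$ is translation invariant, they give
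\begin{equation}\label{eq:jensen}
e^{-T(\tilde E_L+\delta)}\le(\xi,e^{-TH}\xi)\le\mathbb E\,\|P_m\mathcal UP_m\| .
\end{equation}

Fix $T$ and the path, and take $L$ so large that the finite volume operator $K$ has norm at most $2/3$. Then $D_L\ne0$. By the generalized Wick theorem \cite{BB}, $\mathcal U$ has the normal ordered form
\[
\mathcal U=D_L\,e^{A_+}\,\Gamma_{\rm ex}(B)\,e^{A_-}.
\]
Here $A_+$ creates a particle-hole pair, $A_-$ annihilates one, and $\Gamma_{\rm ex}(B)$ applies the operator $B$ to each excitation. The kernels of $A_\pm$ and $B$ are the matrix elements of $\mathcal U/D_L$ which involve two excitations in total. By the Dyson series they are given, up to signs and transposition, by
\[
M_{ab}=\iint S(a-t)\theta_t^*\,(1+K)^{-1}(t,s)\,g(\sgn V)\theta_sS(s-b)\,dt\,ds .
\]
For $A_\pm$ one has $a=b\in\{0,T\}$. For $B$ one has $\{a,b\}=\{0,T\}$, and the free term $e^{-T|\epsilon|}$ is added.

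Since $\|S(t)\|\le1$, we have $\|M_{ab}\|\le CT$. If $a=b$, one of the two factors $S$ has a negative argument and so contains $\Pi$. As $\|\theta_t\Pi\|_{\HS}\le C$, this gives $\|M_{aa}\|_{\HS}\le CT$. Consequently
\[
\|P_m\mathcal UP_m\|\le C_m(1+T)^m|D_L| .
\]
For every path and every $L$ we also have $\|\mathcal U\|\le e^{CT}$, by Lemma \ref{lm:prelim}(a). Fatou's lemma and \eqref{eq:jensen} then yield
\[
e^{-T(E_*+\delta)}\le C_m(1+T)^mG(T).
\]
We let $T\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Cut the path at time $T$, and put $Y_t=X_{T+t}-X_T$ and $Y'_s=X_{T-s}-X_T$. By \eqref{eq:G} and the invariance of $D$ under time reversal,
\[
\frac{G(2T)}{G(T)^2}=(\mathbb E_T\otimes\mathbb E_T)\,e^{\Phi([0,T],[T,2T])},
\]
where $Y$ and $Y'$ are independent with law $\mathbb P_T$. By \eqref{eq:Phi} and \eqref{eq:HS}, with $\beta=Cg^2$,
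\[
|\Phi([0,T],[T,2T])|\le\beta\Big(1+\sum_{j\ge0}\Xi_j\Big),\qquad\Xi_j=4^{-j-1}\iint\frac{ds\,dt}{1+|Y_t-Y'_s|}.
\]
The integral runs over $s,t\in[0,T]$ with $2^j\le\max(s,t)<2^{j+1}$, so $0\le\Xi_j\le1$.

We apply Lemma \ref{lm:recoil} to the path with the larger time argument, the other path being fixed. This shows that the mean of $\Xi_j$ is at most $2^{-\gamma(j-j_0)}$, for some integer $0\le j_0\le C\log(2+\kappa^{-1})$. A telescoping sum gives
\[
\exp\Big(\beta\sum_{j\ge j_0}\Xi_j\Big)\le1+\beta\sum_{j\ge j_0}e^{\beta(j-j_0+1)}\,\Xi_j .
\]
If $g_0$ is so small that $e^\beta\le2^{\gamma/2}$, the right side has mean at most $1+C\beta$. Hence, for all $T>0$,
\begin{equation}
G(2T)\le\Theta\,G(T)^2,\qquad\Theta=(2+\kappa^{-1})^{Cg^2}.
\end{equation}
Iterating, we get $\Theta G(T)\ge(\Theta G(2^jT))^{2^{-j}}$ for every $j$. By Lemma \ref{lm:threshold} it follows that
\[
\Theta^{-1}e^{-TE_*}\le G(T)\le\exp\big(-T\limsup_{L\to\infty}E_L\big),
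\]
the upper bound being immediate from \eqref{eq:G}.

Letting $T\to\infty$ and using $\tilde E_L\le E_L$, we see that $E_L\to E_*$. Therefore $\mathcal G_L(T)$ converges to $e^{TE_*}G(T)$, which is at least $\Theta^{-1}$ for every $T$. This is \eqref{eq:Zlower}.
\end{proof}

\appendix

\section{The map $\mu\mapsto E(\mu)$ in dimension one}

This appendix contains the proof of Theorem \ref{thm:energy}. We first show that the excitation energy of an approximate ground state lies near the impurity. We then establish a Feynman--Hellmann formula for such states. Finally we remove the potential $w$ by a change of variables. Constants may depend on $g$, $\kappa$, $V$ and, locally uniformly, on $\mu$.

\subsection{Localization of the energy}

The energy density of the Fermi sea is
\[
\bar e_L=L^{-1}\Tr\Pi\epsilon=-\tfrac23\mu\varrho+O(L^{-2}).
\]
For a real function $f$ on $\mathbb T_L$ define the quadratic form
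\begin{equation}
e(f)=\dG\big(\tfrac12(f\epsilon+\epsilon f)\big)-\bar e_L\int f .
\end{equation}
It is linear in $f$, and $e(1)=H_f$. The next lemma is a simple quantum energy inequality; compare \cite{FM}.

\begin{lemma}\label{lm:QEI}
For every real $b\in \mathrm C^2(\mathbb T_L)$,
\begin{equation}\label{eq:QEI}
e(b^2)+\dG(b'^2)=\dG(b\epsilon b)-\bar e_L\int b^2\ \ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The identity is the IMS formula $b\epsilon b=\frac12(b^2\epsilon+\epsilon b^2)+b'^2$. For the inequality, note that $b\epsilon b\ge b\Pi\epsilon b$. The last operator is non-positive and has trace $\bar e_L\int b^2$.
\end{proof}

Fix smooth real functions $c,s$ with $c^2+s^2=1$, such that $c=1$ on $[-2,2]$ and $s=1$ outside $[-3,3]$. Put $c_R=c(\cdot/R)$ and $s_R=s(\cdot/R)$, where $R\ge1$ and $\operatorname{supp}V\subset[-R,R]$.

\begin{lemma}\label{lm:glue}
Let $L,L'\ge8R$. Let $\xi$ be a unit vector in the form domain of $H$ on the ring of length $L$, supported in $|X|\le R$. Then
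\begin{equation}\label{eq:glue}
\tilde E_{L'}\le\langle H\rangle_\xi-\langle e(s_R^2)\rangle_\xi+CR^{-1}\langle H_f+1\rangle_\xi .
\end{equation}
\end{lemma}

\begin{proof}
Identify the intervals $[-3R,3R]$ of the two rings. The map
\[
(f,f')\mapsto(c_Rf+s_Rf',\,-s_Rf+c_Rf')
\]
is unitary from $\mathrm L^2(\mathbb T_L)\oplus\mathrm L^2(\mathbb T_{L'})$ to $\mathrm L^2(\mathbb T_{L'})\oplus\mathrm L^2(\mathbb T_L)$. Apply its second quantization to the product of $\xi$ with the Fermi sea of $\mathbb T_{L'}$, and trace out the second Fock space. The result is a mixed trial state on $\mathbb T_{L'}$.

In this state the expectations of $p_X^2$ and of $\dG(V_X)$ are the same as in $\xi$. Terms which mix the two gases have zero expectation, because the Fermi sea has a definite number of particles. So the expectation of $H_f$ is
\[
\langle\dG(c_R\epsilon c_R)\rangle_\xi+\Tr(\Pi s_R\epsilon s_R)-L'\bar e_{L'},
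\]
where the trace is taken on $\mathbb T_{L'}$. By the IMS formula this equals
\[
\big\langle H_f-e(s_R^2)+\dG(c_R'^2)\big\rangle_\xi+\varrho\int s_R'^2+(\bar e_L-\bar e_{L'})\int c_R^2 .
\]
We conclude with \eqref{eq:crude}.
\end{proof}

By IMS localization in $X$ and translation invariance, there is a vector $\xi$ as in Lemma \ref{lm:glue} with $\langle H\rangle_\xi\le\tilde E_L+CR^{-2}$. By \eqref{eq:QEI} and \eqref{eq:crude}, $\langle e(s_R^2)\rangle_\xi\ge-C/R$. Taking $8R=\min(L,L')$ in \eqref{eq:glue}, we find that $\tilde E_L$ is a Cauchy sequence. By Lemma \ref{lm:prelim}(c), the limit $E(\mu)=\lim E_L$ exists.

\subsection{Proof of Theorem \ref{thm:energy}}

The derivative of $H$ under a compression of the ring is
\begin{equation}
\mathcal D=\kappa p_X^2+H_f-\frac g2\,\dG\big((xV')_X\big).
\end{equation}
By Lemma \ref{lm:prelim}(a), $\pm\mathcal D\le C(H-E_L+1)$ on the $N$-fermion subspace.

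\begin{lemma}\label{lm:FH}
The function $E$ is locally semiconcave. Let $\xi_L$ be unit vectors with $N$ fermions such that $\langle H\rangle_{\xi_L}-E_L\to0$ along a sequence $L\to\infty$. Then every limit point of $\mu^{-1}\langle\mathcal D\rangle_{\xi_L}$ belongs to $\partial E(\mu)$.
\end{lemma}

\begin{proof}
Let $z$ be small. The system with the same $N$ and with Fermi energy $\mu(1+z)$ lives on a ring of length $L/\sqrt{1+z}$. After a dilation its Hamiltonian becomes
\[
(1+z)(\kappa p_X^2+H_f)+g\,\dG\Big(V\Big(\frac{\cdot-X}{\sqrt{1+z}}\Big)\Big).
\]
By \eqref{eq:crude}, this differs from $H+z\mathcal D$ by a form bounded by $Cz^2(H_f+1)$. We use $\xi_L$ as a trial state. If $\mu\nu$ is a limit point of $\langle\mathcal D\rangle_{\xi_L}$, we obtain
\[
E(\mu+\mu z)\le E(\mu)+\mu z\nu+Cz^2 .
\]
Such limit points exist for every $\mu$, so $E$ is locally semiconcave. Letting $z\to0$ from either side gives $\nu\in\partial E(\mu)$.
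\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}(i)]
Only the last assertion remains to be proved. Under its hypotheses $W=-\frac g2xV'$ is non-negative and not identically zero. So $W\ge c_2|f\rangle\langle f|$ for some $c_2>0$ and some normalized smooth function $f\ge0$ of compact support.

Let $f_1=\one(\epsilon\le-\mu/2)f$. Its norm is bounded below for large $L$. For a unit vector $\zeta\in\mathcal F$, the anticommutation relations give
\[
\|f_1\|^2\le\|a(f)\zeta\|+\|a^*(f_1)\zeta\|\le C\langle\dG(W)\rangle_\zeta^{1/2}+C\langle H_f\rangle_\zeta^{1/2}.
\]
The same holds for every translate of $W$. Hence $\mathcal D\ge c_3>0$ for large $L$, locally uniformly in $\mu$. By Lemma \ref{lm:FH}, $E'(\mu'-)\ge c_3/\mu'$ for $\mu'$ near $\mu$. Letting $\mu'\downarrow\mu$ gives $E'(\mu+)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}(ii)]
Below, $o(1)$ denotes a quantity which tends to $0$ as $t\to\infty$, uniformly in $L\ge t$, in $w$ and in the vector considered.

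IMS localization of $X$ to intervals of length $t^{2/3}$ costs $O(t^{-4/3})$. On such an interval $w$ varies by $O(t^{-4/3})$. The class \eqref{eq:slow} is translation invariant. So it is enough to prove \eqref{eq:key}, with $w(0)$ in place of $w(X)$, in a unit vector $\psi$ supported in $|X|\le t^{2/3}$.

\emph{Step 1: a Liouville transformation.} Choose the constant $a$ so that the function $z=(a-w)/\mu$ satisfies $\int\sqrt{1+z}=L$. This means $\int z/(1+\sqrt{1+z})=0$. Thus $a$ is a weighted mean of $w$, and $|a|\le C/L$. In particular $z$ obeys bounds of the form \eqref{eq:slow}.

The map $\phi(x)=\int_0^x\sqrt{1+z}$ is a diffeomorphism of $\mathbb T_L$. Let $Wf=\sqrt{\phi'}\,f\circ\phi$ and $b=\phi'\circ\phi^{-1}$. Then $W^*pW=bp-\frac i2b'$. Since $\mu(b^2-1)+w\circ\phi^{-1}=a$, we obtain
\[
W^*(\epsilon+w)W=b\epsilon b+a+\tfrac12bb''-\tfrac14b'^2 .
\]
The functions $bb''$ and $b'^2$ are $O(t^{-2})$ in $\mathrm L^1$ and in $\mathrm L^\infty$.

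Let $W$ act on all $N+1$ variables, and write $\psi=W\xi$. By \eqref{eq:QEI} and \eqref{eq:crude},
\begin{equation}\label{eq:gas}
\langle H_f+\dG(w)\rangle_\psi=\langle e(b^2)\rangle_\xi+\mathcal E+O(t^{-2})\langle H_f+1\rangle_\xi,
\end{equation}
where
\[
\mathcal E=\bar e_L\int\big((1+z)^{3/2}-1\big)+aN .
\]
We expand to second order in $z$, and use $N=\varrho L$ and $\varrho/(4\mu)=1/(2\pi v)$. This gives
\begin{equation}\label{eq:TF}
\mathcal E=\varrho\int w-\frac1{2\pi v}\int w^2+O(L^{-1}+t^{-2}).
\end{equation}

\emph{Step 2: the impurity.} Put $R=2t^{2/3}$, $z_0=z(0)$ and $\Delta=\langle H\rangle_\xi-E_L\ge0$. The vector $\xi$ is supported in $|X|\le R$, and $b^2=1+z_0+O(t^{-4/3})$ on $[-3R,3R]$. For $x$ and $X$ in this interval,
\[
\phi^{-1}(x)-\phi^{-1}(X)=(x-X)\big(1-z_0/2+O(t^{-4/3})\big).
\]
So, up to $O(t^{-4/3})(1+\Delta)$, the transformation multiplies $\kappa p_X^2$ by $1+z_0$ and replaces $V$ by $V-\frac{z_0}2xV'$. Combining this with \eqref{eq:gas}, we get
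\begin{equation}\label{eq:expansion}
\langle H-E_L+\dG(w)\rangle_\psi=\mathcal E+\Delta+z_0\langle\mathcal D\rangle_\xi+t^{-1}\langle e(f)\rangle_\xi+O(t^{-4/3})(1+\Delta),
\end{equation}
where $f=t(b^2-1-z_0)$.

\emph{Step 3: the energy far from the impurity.} The function $f$ is bounded, and it is $O(t^{-1/3})$ on $[-3R,3R]$. So there is a constant $c_4$ such that
\[
f_\pm:=2c_4(s_R^2+t^{-1/3})\pm f\ \ge\ c_4(s_R^2+t^{-1/3}).
\]
It follows that $f_\pm'^2/f_\pm\le C(s_R'^2+t^{1/3}f'^2)$, which is $O(t^{-2/3})$ in $\mathrm L^1$ and in $\mathrm L^\infty$. We apply \eqref{eq:QEI} to $\sqrt{f_\pm}$, then \eqref{eq:glue} with $L'=L$, and finally Lemma \ref{lm:prelim}(c). The result is
\[
|\langle e(f)\rangle_\xi|\le2c_4\langle e(s_R^2)\rangle_\xi+Ct^{-1/3}(1+\Delta)\le C\Delta+o(1).
\]
Thus, for $t$ large, \eqref{eq:expansion} implies
\begin{equation}\label{eq:last}
\langle H-E_L+\dG(w)\rangle_\psi\ge\mathcal E+\tfrac12\Delta+z_0\langle\mathcal D\rangle_\xi-\frac{o(1)}t .
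\end{equation}

\emph{Step 4: replacing $\mathcal D$ by a number.} Recall that $|z_0\langle\mathcal D\rangle_\xi|\le Ct^{-1}(1+\Delta)$. If $\Delta\ge t^{-1/2}$, the right side of \eqref{eq:last} exceeds $\mathcal E+\frac14t^{-1/2}$ for large $t$. By \eqref{eq:TF} this is stronger than \eqref{eq:key}.

If $\Delta<t^{-1/2}$, Lemma \ref{lm:FH} shows that $\langle\mathcal D\rangle_\xi=\mu\nu+o(1)$ for some $\nu\in\partial E(\mu)$. Since $\mu z_0=-w(0)+O(L^{-1})$,
\[
z_0\langle\mathcal D\rangle_\xi\ge-\max_{\nu\in\partial E(\mu)}\nu\,w(0)-\frac CL-\frac{o(1)}t .
\]
Inserting this and \eqref{eq:TF} into \eqref{eq:last} proves \eqref{eq:key}.
\end{proof}

\begin{thebibliography}{GKMO}

\bibitem[AFGG]{AFGG} L. Amour, J. Faupin, B. Gr\'ebert and J.-C. Guillot, \emph{On the infrared problem for the dressed non-relativistic electron in a magnetic field}, Contemp. Math. \textbf{500} (2009).

\bibitem[AN]{AN} M. Aizenman and C. M. Newman, \emph{Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models}, Comm. Math. Phys. \textbf{107} (1986).

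\bibitem[An1]{An1} P. W. Anderson, \emph{Infrared catastrophe in Fermi gases with local scattering potentials}, Phys. Rev. Lett. \textbf{18} (1967).

\bibitem[An2]{An2} P. W. Anderson, \emph{``Luttinger-liquid'' behavior of the normal metallic state of the 2D Hubbard model}, Phys. Rev. Lett. \textbf{64} (1990).

\bibitem[BB]{BB} R. Balian and E. Br\'ezin, \emph{Nonunitary Bogoliubov transformations and extension of Wick's theorem}, Nuovo Cimento B \textbf{64} (1969).

\bibitem[BP]{BP} V. Betz and S. Polzer, \emph{A functional central limit theorem for polaron path measures}, Comm. Pure Appl. Math. \textbf{75} (2022).

\bibitem[CZ]{CZ} H. Castella and X. Zotos, \emph{Exact calculation of spectral properties of a particle interacting with a one-dimensional fermionic system}, Phys. Rev. B \textbf{47} (1993).

\bibitem[Da]{Da} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. \textbf{109} (1987).

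\bibitem[FM]{FM} C. J. Fewster and B. Mistry, \emph{Quantum weak energy inequalities for the Dirac field in flat spacetime}, Phys. Rev. D \textbf{68} (2003).

\bibitem[GKM]{GKM} M. Gebert, H. K\"uttler and P. M\"uller, \emph{Anderson's orthogonality catastrophe}, Comm. Math. Phys. \textbf{329} (2014).

\bibitem[GKMO]{GKMO} M. Gebert, H. K\"uttler, P. M\"uller and P. Otte, \emph{The exponent in the orthogonality catastrophe for Fermi gases}, J. Spectr. Theory \textbf{6} (2016).

\bibitem[GL]{GL} M. Griesemer and U. Linden, \emph{Spectral theory of the Fermi polaron}, Ann. Henri Poincar\'e \textbf{20} (2019).

\bibitem[GPZ]{GPZ} O. Gamayun, A. G. Pronko and M. B. Zvonarev, \emph{Impurity Green's function of a one-dimensional Fermi gas}, Nuclear Phys. B \textbf{892} (2015).

\bibitem[ISG]{ISG} A. Imambekov, T. L. Schmidt and L. I. Glazman, \emph{One-dimensional quantum liquids: beyond the Luttinger liquid paradigm}, Rev. Mod. Phys. \textbf{84} (2012).

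\bibitem[JMPP]{JMPP} M. Jeblick, D. Mitrouskas, S. Petrat and P. Pickl, \emph{Free time evolution of a tracer particle coupled to a Fermi gas in the high-density limit}, Comm. Math. Phys. \textbf{356} (2017).

\bibitem[KG]{KG} A. Kamenev and L. I. Glazman, \emph{Dynamics of a one-dimensional spinor Bose liquid: a phenomenological approach}, Phys. Rev. A \textbf{80} (2009).

\bibitem[KOS]{KOS} H. K\"uttler, P. Otte and W. Spitzer, \emph{Anderson's orthogonality catastrophe for one-dimensional systems}, Ann. Henri Poincar\'e \textbf{15} (2014).

\bibitem[LMS]{LMS} J. L\H orinczi, R. A. Minlos and H. Spohn, \emph{The infrared behaviour in Nelson's model of a quantum particle coupled to a massless scalar field}, Ann. Henri Poincar\'e \textbf{3} (2002).

\bibitem[MRT]{MRT} E. M\"uller-Hartmann, T. V. Ramakrishnan and G. Toulouse, \emph{Localized dynamic perturbations in metals}, Phys. Rev. B \textbf{3} (1971).

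\bibitem[MS]{MS} T. Moser and R. Seiringer, \emph{Energy contribution of a point-interacting impurity in a Fermi gas}, Ann. Henri Poincar\'e \textbf{20} (2019).

\bibitem[MV]{MV} C. Mukherjee and S. R. S. Varadhan, \emph{Identification of the polaron measure I: fixed coupling regime and the central limit theorem for large times}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem[No]{No} P. Nozi\`eres, \emph{The effect of recoil on edge singularities}, J. Phys. I France \textbf{4} (1994).

\bibitem[PS]{PS} N. Prokof'ev and B. Svistunov, \emph{Fermi-polaron problem: diagrammatic Monte Carlo method for divergent sign-alternating series}, Phys. Rev. B \textbf{77} (2008).

\bibitem[RK]{RK} A. Rosch and T. Kopp, \emph{Heavy particle in a $d$-dimensional fermionic bath: a strong coupling approach}, Phys. Rev. Lett. \textbf{75} (1995).

\bibitem[Si]{Si} B. Simon, \emph{Orthogonal Polynomials on the Unit Circle, Part 1}, Amer. Math. Soc., 2005.

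\bibitem[SWSZ]{SWSZ} A. Schirotzek, C.-H. Wu, A. Sommer and M. W. Zwierlein, \emph{Observation of Fermi polarons in a tunable Fermi liquid of ultracold atoms}, Phys. Rev. Lett. \textbf{102} (2009).

\end{thebibliography}

\end{document}
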